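\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Maximal operators and folded paths]{Uncentered maximal operators and folded paths in symmetric spaces of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

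\begin{abstract}
We determine the endpoint behavior of the uncentered Hardy--Littlewood maximal operator on every symmetric space of noncompact type. The balls in which a set $E$ has density greater than $\delta$ cover a set of measure at most $C\delta^{-2}\log^{2\ell-2}(e/\delta)\,|E|$, where $\ell$ is the number of reflections in the Weyl group, and this bound is optimal for every $\delta$. The rank one case is a theorem of Ionescu. The proof approximates geodesics by folded paths indexed by chains in the Bruhat order.
\end{abstract}

\maketitle

\section{Introduction}

In Euclidean space, the centered and uncentered Hardy--Littlewood maximal operators are pointwise comparable. On a Riemannian symmetric space $X=G/K$ of noncompact type, volume grows exponentially and the two operators behave very differently. The centered operator is still of weak type $(1,1)$. The uncentered operator
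\[
\cM f(x)=\sup_{B\ni x}\frac{1}{|B|}\int_B|f|,
\]
where $B$ ranges over open geodesic balls, is bounded on $L^p(X)$ only for $p>2$. Its behavior at the critical exponent measures how much of the Vitali covering lemma survives in $X$.

This paper finds that behavior in arbitrary rank. The main tool is an archimedean version of the folded paths which describe retractions of affine buildings from a chamber at infinity. Such a path can fold once for each reflection in the Weyl group, and the freedom to choose the times of the folds accounts exactly for the logarithmic factor in the answer.

\subsection{History of the problem}

Clerc and Stein proved that the centered maximal operator is bounded on $L^p(X)$ for $p>1$ \cite{CS}, and Str\"omberg established its weak type $(1,1)$ \cite{Str}. Both theorems hold in every rank.

The uncentered operator was studied by Ionescu. In \cite{Ion1} he proved, again in every rank, that $\cM$ is bounded on $L^p(X)$ precisely when $p>2$, and he deduced a covering lemma. In \cite{Ion2} he obtained the endpoint estimate in rank one: $\cM$ maps $L^{2,1}(X)$ to $L^{2,\infty}(X)$. That result accompanies his endpoint form of the Kunze--Stein phenomenon, which completes work of Cowling \cite{Cow}. Veca proved the analogs for homogeneous trees \cite{Vec}.

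Ionescu also observed that the rank one endpoint estimate does not carry over to all spaces of higher rank. For such spaces, \cite{Ion1} gives $|\{\cM 1_E>\delta\}|\le C_\varepsilon\delta^{-2-\varepsilon}|E|$ for every $\varepsilon>0$. To our knowledge, the correct endpoint estimate in higher rank has remained open.

\subsection{Main results and key ideas}

Let $r$ be the rank of $X$, and let $\ell$ be the number of indivisible positive restricted roots. Equivalently, $\ell$ is the length of the longest element $w_0$ of the Weyl group. The remaining notation is standard, and is fixed in Section~\ref{sec:notation}.

\begin{thm}\label{thm:main}
Let $X$ be a symmetric space of noncompact type. For $0<\delta<1$,
\[
\sup_{0<|E|<\infty}\frac{|\{x\in X : \cM 1_E(x)>\delta\}|}{|E|}\ \asymp\ \delta^{-2}\log^{2\ell-2}(e/\delta),
\]
with constants depending only on $X$.
\end{thm}

Since $\ell=1$ exactly when $r=1$, the operator $\cM$ is of restricted weak type $(2,2)$ if and only if $X$ has rank one. For $SL_n(\R)/SO(n)$, the exponent of the logarithm is $n^2-n-2$. The theorem has the following consequences, in which $f^*$ denotes the decreasing rearrangement of $f$.

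\begin{corollary}\label{cor:main}
Let $X$ be a symmetric space of noncompact type.
\begin{enumerate}
\item For every measurable $f$ and every $t>0$,
\[
(\cM f)^*(t)\lesssim\int_0^1 f^*(ts)\,s^{-1/2}\log^{\ell-1}(e/s)\,ds.
\]
\item For $2<p\le 3$, we have $\|\cM\|_{L^p\to L^p}\asymp(p-2)^{-\ell}$.
\item Every finite family of balls, with union $U$, has a subfamily $\{B_j\}$ such that $|U|\lesssim|\bigcup_j B_j|$ and, for all $m\ge1$,
\[
\Big|\Big\{\sum\nolimits_j1_{B_j}>m\Big\}\Big|\lesssim m^{-2}\log^{2\ell-2}(em)\,|U|.
\]
\end{enumerate}
\end{corollary}

In rank one, Ionescu bounds $\cM$ by a centered operator normalized by the square root of the volume. We also obtain the sharp higher rank version of his estimate for that operator. For $\lambda$ in the closed Weyl chamber $\fa^+$, let $D_\lambda(x)$ be the \emph{shell} of points whose vector-valued distance from $x$ is within $1$ of $\lambda$. Put $\br\lambda=1+|\lambda|$.

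\begin{thm}\label{thm:centered}
The operator
\[
\cS f(x)=\sup_{\lambda\in\fa^+}\ \br\lambda^{1-\ell}e^{-\rho(\lambda)}\int_{D_\lambda(x)}|f|
\]
maps $L^{2,1}(X)$ boundedly to $L^{2,\infty}(X)$. This fails if $1-\ell$ is replaced by any larger exponent.
\end{thm}

Both upper bounds come from one pointwise inequality. Identify $X$ with the solvable group $S=NA$, and let $\cQ\subset\fa$ be the closed cone spanned by the positive roots. The \emph{admissible} operators of Definition~\ref{def:admissible} are bounded on $L^p(X)$ for all $p>1$.

\begin{thm}\label{thm:pointwise}
There exist an admissible operator $\cN$ and a constant $C$ such that, for all Borel functions $f\ge0$, all $x\in S$, and all $\lambda\in\fa^+$,
\begin{equation}\label{eq:pointwise}
\int_{D_\lambda(x)}f\ \le\ Ce^{2\rho(\lambda)}\int_{\substack{\eta\in\cQ\\ |\eta|\le C\br\lambda}}\br\eta^{\ell-r}e^{-\rho(\eta)}\,\cN f\big(xe^{w_0\lambda+\eta}\big)\,d\eta.
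\end{equation}
\end{thm}

To prove Theorem~\ref{thm:pointwise}, we write each point of a regular shell as a product in $S$ of $\ell+1$ elements of $A$, separated by bounded factors. The logarithms of these elements form a folded path, whose directions increase in the Bruhat order. The points attached to a given path form a tube. The volume of the tube is controlled by the endpoint of the path, and averaging over it is controlled by one-parameter maximal operators along root subgroups. The factor $\br\eta^{\ell-r}$ counts the paths with a given endpoint. It depends on $\eta$ and not on $\lambda$, and this is what makes the loss in Theorem~\ref{thm:main} independent of the radii of the balls.

Our folded paths are modeled on the Lakshmibai--Seshadri paths of Littelmann \cite{Lit}, and on their interpretation through retractions of buildings by Gaussent and Littelmann \cite{GL} and by Kapovich and Millson \cite{KM}. We produce them by the usual compactness argument for broken trajectories, applied to the flows on flag manifolds studied by Duistermaat, Kolk, and Varadarajan \cite{DKV}. The use of Iwasawa coordinates and of maximal operators on $N$ goes back to \cite{Str,Ion1,Ion2}. The one-dimensional estimate in Lemma~\ref{lem:I} is the mechanism behind the rank one theorem of \cite{Ion2}.

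\subsection{Discussion of related questions}

The proof of Theorem~\ref{thm:main} uses the $L^p$ theorem of \cite{Ion1} once, at a fixed density, in order to replace each ball by a fixed proportion of it. Theorems~\ref{thm:centered} and~\ref{thm:pointwise} do not depend on that result.

Theorem~\ref{thm:centered} gives endpoint bounds for convolution with $K$-bi-invariant kernels. We do not treat the endpoint Kunze--Stein inequality for three arbitrary functions on $G$, which is the other main result of \cite{Ion2} in rank one.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and lists the results that we quote. In Section~\ref{sec:paths} we define and count folded paths, and show that they approximate geodesics. Theorem~\ref{thm:pointwise} is proved in Section~\ref{sec:shells}. We deduce the upper bounds in Section~\ref{sec:upper}. Section~\ref{sec:sharp} contains the matching examples and completes the proofs.

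\section{Preliminaries}\label{sec:prelim}

We set up notation in Section~\ref{sec:notation}, following \cite{Hel} for the structure theory. Section~\ref{sec:quoted} states the results taken from the literature, and Section~\ref{sec:admissible} introduces the auxiliary maximal operators.

\subsection{Notation}\label{sec:notation}

Let $G$ be a connected noncompact real semisimple Lie group with finite center, with Iwasawa decomposition $G=NAK$. Let $X=G/K$, with base point $o$. Write $\fa$ and $\fn$ for the Lie algebras of $A$ and $N$, and $\Sigma^+$ for the set of roots of $\fa$ in $\fn$. The multiplicity of $\alpha$ is $m_\alpha$, and $\rho=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\alpha$. We give $X$ the metric induced by the Killing form, rescaled so that $|\rho|=1$, and use it to identify $\fa$ with $\fa^*$. The vector $\rho$ lies in the interior of $\fa^+$, and $|\eta|\asymp\rho(\eta)$ for $\eta\in\cQ$. The map $-w_0$ fixes $\rho$ and preserves $\cQ$. We set $\cQ_1=\{\eta\in\cQ:|\eta|\le1\}$.

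Let $M$ be the centralizer of $A$ in $K$, let $P=MAN$, and let $\overline N$ be opposite to $N$. For $w$ in the Weyl group $W$, fix a representative $\dot w\in K$. The dominant $W$-conjugate of $\gamma\in\fa$ is denoted by $\gamma^+$. The Cartan projection $\kappa(g)\in\fa^+$ is defined by $g\in Ke^{\kappa(g)}K$. Thus $d(o,go)=|\kappa(g)|$, and $D_\lambda(go)=gD_\lambda$, where
\[
D_\lambda=\{y\in X:|\kappa(y)-\lambda|\le1\}.
\]

We identify $S=NA$ with $X$ by $x\mapsto xo$, and all products of points are taken in $S$. The Riemannian measure is a left Haar measure on $S$, given by $dx=e^{-2\rho(H)}dn\,dH$ for $x=ne^H$. Hence the right translation $R_Hf(x)=f(xe^H)$ satisfies
\begin{equation}\label{eq:modular}
\int_SR_Hf=e^{2\rho(H)}\int_Sf,
\end{equation}
while right translations by $N$ preserve $dx$.

The \emph{depth} of $x=ne^H$ is $h(x)=-\rho(H)$. It defines a homomorphism $S\to\R$, and $|h(x)|\le d(o,x)$. Its kernel $S_0=N\exp(\rho^\perp)$ is unimodular. If $dz$ is the Haar measure of $S_0$, then
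\begin{equation}\label{eq:coords}
dx=e^{2u}\,dz\,du\qquad\text{for }x=ze^{-u\rho},\ z\in S_0,\ u\in\R.
\end{equation}

We use the Lorentz norm $\|f\|_{2,1}=\int_0^\infty|\{|f|>a\}|^{1/2}da$. All sets and functions are taken to be Borel. The constants implicit in $\lesssim$ and $\asymp$ depend only on $X$ and on any compact sets fixed in the statement at hand.

\subsection{Results from the literature}\label{sec:quoted}

The Cartan projection satisfies the triangle inequalities
\begin{equation}\label{eq:triangle}
\kappa(g)+\kappa(g')-\kappa(gg')\in\cQ\qquad\text{and}\qquad|\kappa(gg')-\kappa(g')|\le|\kappa(g)|;
\end{equation}
see for example \cite{KLM}. The group $G$ is the disjoint union of the Bruhat cells $P\dot wN=P\dot wP$. If $\dot w$ lies in the closure of $P\dot w'N$, then $w\le w'$ in the Bruhat order \cite{BT}.

In polar coordinates, the density of the measure on $X$ is $O(e^{2\rho(\lambda)})$, and is comparable to $e^{2\rho(\lambda)}$ at distance at least $1$ from the walls of $\fa^+$. The volume of a ball of radius $R\ge1$ is therefore
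\begin{equation}\label{eq:volume}
V(R)\asymp R^{(r-1)/2}e^{2R};
\end{equation}
see \cite{Str}. The basic spherical function is $\varphi_0(x)=\int_Ke^{-h(kx)}dk$. By Anker \cite{Ank},
\begin{equation}\label{eq:anker}
\varphi_0(e^\lambda o)\asymp e^{-\rho(\lambda)}\prod_{\alpha}\big(1+\alpha(\lambda)\big)\qquad(\lambda\in\fa^+),
\end{equation}
where the product runs over the $\ell$ indivisible positive roots.

The groups $S$ and $S_0$ are solvable, and hence amenable. By \cite{EG}, each of them has the following \emph{F{\o}lner property}: given a compact subset $Y$, there is a compact set $F$ of positive measure such that the right Haar measure of $FY$ is at most twice that of $F$.

\begin{thm}[\cite{Ion1}]\label{thm:ionescu}
On every symmetric space of noncompact type, $\cM$ is bounded on $L^p$ for $2<p\le\infty$.
\end{thm}

\subsection{Admissible operators}\label{sec:admissible}

\begin{definition}\label{def:admissible}
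An operator on nonnegative functions on $S$ is \emph{admissible} if it is sublinear and monotone, is bounded on $L^p(S)$ for $1<p<\infty$ and in the supremum norm, and commutes with $R_H$ for every $H\in\fa$.
\end{definition}

Sums and compositions of admissible operators are admissible. By the Marcinkiewicz interpolation theorem for Lorentz spaces \cite{Hun}, admissible operators are bounded on $L^{2,1}(S)$.

Fix a basis $Y_1,\dots,Y_d$ of $\fn$ consisting of root vectors, and a constant $c>0$. We will use the operators
\begin{align*}
\cM_if(x)&=\sup_{b>0}\frac1{2b}\int_{-b}^bf(x\exp tY_i)\,dt,\\
\cM_\perp f(x)&=\sup_{b>0}\,b^{1-r}\int_{\xi\in\rho^\perp,\ |\xi|\le b}f(xe^\xi)\,d\xi,\\
\mathcal A_cf(x)&=\int_{|H|\le c}f(xe^H)\,dH,
\end{align*}
where $\cM_\perp$ is the identity if $r=1$. All three are admissible. Indeed, $\cM_i$ and $\cM_\perp$ are the maximal operators of measure-preserving actions of $\R$ and $\R^{r-1}$, so their $L^p$ bounds follow by transference \cite{Cal}. The bound for $\mathcal A_c$ follows from \eqref{eq:modular}. Finally, $\cM_i$ commutes with $R_H$ because conjugation by $e^H$ only rescales $Y_i$.

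\section{Geodesics and folded paths}\label{sec:paths}

The goal of this section is Proposition~\ref{prop:shadow}, which covers a regular shell by tubes around folded paths. We define and count these paths in Section~\ref{sec:count}, and relate them to geodesics in Section~\ref{sec:shadow}. Throughout, $\cV$ is a fixed compact neighborhood of $\rho$ in the unit sphere of $\fa$, contained in the interior of $\fa^+$.

\subsection{Counting folded paths}\label{sec:count}

\begin{definition}\label{def:path}
Let $\lambda=tv$, where $v\in\cV$ and $t>0$. A \emph{folded path of shape $\lambda$} is a pair $\pi$ consisting of a maximal chain $1=\sigma_0<\sigma_1<\dots<\sigma_\ell=w_0$ in the Bruhat order and a sequence of integers $0\le\tau_1\le\dots\le\tau_\ell\le t$. Put $\tau_0=0$ and $\tau_{\ell+1}=t$. The \emph{steps} and the \emph{excess} of $\pi$ are
\[
\gamma_j=(\tau_{j+1}-\tau_j)\,\sigma_jv\quad(0\le j\le\ell),\qquad\eta(\pi)=\sum_{j=0}^\ell\gamma_j-w_0\lambda.
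\]
For a compact set $\Omega\subset S$, the \emph{tube} of $\pi$ is
\[
T_\Omega(\pi)=\Omega e^{\gamma_0}\Omega e^{\gamma_1}\Omega\cdots\Omega e^{\gamma_\ell}\Omega.
\]
\end{definition}

\begin{example}
In the upper half-plane we have $\ell=1$. A geodesic of length $t$ rises for some time $\tau_1$, turns within a bounded region, and then descends for the remaining time. These two stretches are the steps $\gamma_0$ and $\gamma_1$. For $SL_3(\R)$ there are three fold times and $\fa$ has dimension two, so the paths with a given excess form one-parameter families.
\end{example}

\begin{lemma}\label{lem:count}
Every folded path $\pi$ of shape $\lambda$ satisfies $\eta(\pi)\in\cQ$ and $|\eta(\pi)|\le2|\lambda|$. For each $\eta\in\cQ$, the number of such paths with $|\eta(\pi)-\eta|\le1$ is $O(\br\eta^{\ell-r})$, uniformly in $\lambda$.
\end{lemma}

\begin{proof}
The bound on $|\eta(\pi)|$ is clear. There are finitely many maximal chains, so we may fix one. Write $\sigma_j=s_{\beta_j}\sigma_{j-1}$, where $\beta_j$ is an indivisible positive root. Since $\sigma_{j-1}<\sigma_j$, the root $\sigma_{j-1}^{-1}\beta_j$ is positive. Hence $\sigma_{j-1}v-\sigma_jv=c_j\beta_j$, with $c_j\asymp1$ uniformly for $v\in\cV$. Summation by parts gives
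\[
\eta(\pi)=\sum_{j=1}^\ell\tau_jc_j\beta_j\in\cQ.
\]

We claim that the roots $\beta_j$ span $\fa$. Let $W'$ be the reflection group of the roots lying in their span, with the induced positive system. Each $\sigma_j$ lies in $W'$. As $\beta_j$ and $\sigma_{j-1}^{-1}\beta_j$ are positive, the length of $\sigma_j$ in $W'$ increases strictly with $j$. So $W'$ has at least $\ell$ reflections. It therefore equals $W$, which proves the claim.

Choose $r$ of the roots $\beta_j$ forming a basis. If $|\eta(\pi)-\eta|\le1$, then applying $\rho$ shows that every $\tau_j$ is $O(\br\eta)$. There are thus $O(\br\eta^{\ell-r})$ choices for the fold times outside the basis. Once these are chosen, the other $r$ fold times are determined up to $O(1)$.
\end{proof}

\subsection{Approximating geodesics}\label{sec:shadow}

We first prove a statement about sequences, from which the uniform statement will follow.

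\begin{lemma}\label{lem:broken}
Suppose that $g_k\in G$ converges to a point of $P\dot wN$. Let $v_k\in\cV$ and $t_k\ge0$. After passing to a subsequence, there are a compact set $\Omega\subset P$, a chain $w=\sigma_0<\dots<\sigma_m$, and numbers $t_{k,j}\ge0$ with $\sum_jt_{k,j}=t_k$, such that for all $k$,
\[
g_ke^{t_kv_k}o\in\Omega\, e^{t_{k,0}\sigma_0v_k}\,\Omega\cdots\Omega\, e^{t_{k,m}\sigma_mv_k}\,\Omega\,o.
\]
\end{lemma}

\begin{proof}
We use descending induction on $w$. Let $\overline N_w$ and $N_w$ be the intersections of $\dot w^{-1}\overline N\dot w$ with $\overline N$ and $N$, respectively. The map
\[
P\times\overline N_w\times N_w\to G,\qquad(p,\bar n,n)\mapsto p\dot w\bar nn,
\]
is a diffeomorphism onto the open set $P\overline N\dot w$. The cell $P\dot wN$ is the subset where $\bar n=1$. For large $k$ we may therefore write $g_k=p_k\dot w\bar n_kn_k$, where $p_k$ and $n_k$ converge and $\bar n_k\to1$. For $u\ge0$,
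\begin{equation}\label{eq:flow}
g_ke^{uv_k}=p_k\,e^{u\,wv_k}\,g_k(u),\qquad g_k(u)=\dot w\,\big(e^{-uv_k}\bar n_ke^{uv_k}\big)\big(e^{-uv_k}n_ke^{uv_k}\big).
\end{equation}
Conjugation by $e^{-uv_k}$ contracts $N$ and expands $\overline N$. The exponential rates are bounded above and below, because $\cV$ is a compact set of regular vectors.

Let $u_k$ be the time at which the norm of $\log(e^{-uv_k}\bar n_ke^{uv_k})$ reaches $1$, with $u_k=\infty$ if $\bar n_k=1$. Then $u_k\to\infty$, and the elements $g_k(u)$ with $0\le u\le u_k$ lie in a fixed compact set. If $t_k\le u_k$ for infinitely many $k$, then \eqref{eq:flow} with $u=t_k$ proves the lemma with $m=0$, since $G=PK$. This always happens when $w=w_0$, because $\overline N_{w_0}$ is trivial.

Otherwise we may assume that $u_k<t_k$ for all $k$. The last factor of $g_k(u_k)$ tends to $1$. After passing to a subsequence, $g_k(u_k)$ thus converges to $\dot w\bar n$ for some $\bar n\in\overline N_w\setminus\{1\}$. Let $P\dot w'N$ be the cell containing this limit. Then $w'\ne w$, since $\bar n\neq 1$. The cell is stable under left and right multiplication by $A$, so it contains $\dot we^{u\rho}\bar ne^{-u\rho}$, which tends to $\dot w$ as $u\to\infty$. Hence $w<w'$. By \eqref{eq:flow},
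\[
g_ke^{t_kv_k}=p_k\,e^{u_kwv_k}\cdot g_k(u_k)\,e^{(t_k-u_k)v_k}.
\]
The induction hypothesis, applied to $g_k(u_k)$ and $t_k-u_k$, completes the proof.
\end{proof}

We will need the covering for the slightly thicker shells $D'_\lambda=\{y:|\kappa(y)-\lambda|\le2\}$.

\begin{prop}\label{prop:shadow}
There is a compact set $\Omega\subset S$ such that, for every $\lambda\in\R_{>0}\cV$, the set $D'_\lambda$ is covered by the tubes $T_\Omega(\pi)$ of the folded paths of shape $\lambda$.
\end{prop}

\begin{proof}
We claim that there is a single compact set $\Omega\subset P$ such that every point $ge^{tv}o$, with $g\in K$, $v\in\cV$, and $t\ge0$, lies in a product of the kind appearing in Lemma~\ref{lem:broken}. If not, choose compact sets $\Omega_k$ whose interiors increase to $P$, and a triple $(g_k,v_k,t_k)$ for which $\Omega_k$ fails. A subsequence of $g_k$ converges, and Lemma~\ref{lem:broken} gives a contradiction.

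The compact group $M$ normalizes $S$, commutes with $A$, and fixes $o$. Moving all factors from $M$ to the right, we may take $\Omega\subset S$, and we may assume that $1\in\Omega$. Extend each chain to a maximal one, assigning duration zero to the new elements. Then round the fold times down to integers. This changes each step by a bounded amount, which we absorb into $\Omega$. Finally, each point of $D'_\lambda$ is within distance $2$ of $Ke^\lambda o$, so one more enlargement of $\Omega$ suffices.
\end{proof}

\section{Averages over shells}\label{sec:shells}

In this section we prove Theorem~\ref{thm:pointwise}. Section~\ref{sec:tube} estimates the integral over one tube. In Section~\ref{sec:sum} we sum over folded paths, and then remove the regularity assumption on $\lambda$.

\subsection{Integrating over a tube}\label{sec:tube}

We begin with a single step.

\begin{lemma}\label{lem:step}
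For every compact $\Omega\subset S$ there is an admissible operator $\cN$ such that, for all $f\ge0$, $x\in S$, and $\gamma\in\fa$,
\[
\int_{\Omega e^\gamma\Omega}f(xy)\,dy\lesssim e^{\rho(\gamma^+-\gamma)}\,\cN f(xe^\gamma).
\]
\end{lemma}

\begin{proof}
Let $N'$ be the subgroup of $N$ corresponding to the positive roots with $\alpha(\gamma)<0$, and let $N''$ correspond to the other positive roots. Multiplication $N'\times N''\to N$ is a diffeomorphism which preserves Haar measure. Only finitely many pairs $(N',N'')$ occur, so we may fix one. In this proof, \emph{bounded} means contained in a compact set independent of $\gamma$.

Conjugation by $e^{-\gamma}$ does not expand $N''$. Hence each element of $e^{-\gamma}\Omega e^\gamma\Omega$ is a product $(e^{-\gamma}n_1'e^\gamma)\,y$, with $n_1'\in N'$ and $y\in S$ bounded. Write $y=n_2'n''e^H$, with all three factors bounded. Conjugation by $e^\gamma$ does not expand $N'$, so $n'=n_1'e^\gamma n_2'e^{-\gamma}$ is also bounded. Our element is therefore of the form
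\[
(e^{-\gamma}n'e^\gamma)\,n''e^H,\qquad\text{with }n'\in N',\ n''\in N'',\ H\in\fa\text{ bounded}.
\]

Reorder the basis $Y_1,\dots,Y_d$ so that the vectors tangent to $N'$ come first, and so that within each of the two groups the roots $\alpha_i$ of the $Y_i$ appear in order of increasing height. Then $(t_1,\dots,t_d)\mapsto\exp t_1Y_1\cdots\exp t_dY_d$ is a diffeomorphism onto $N$ which carries Lebesgue measure to a Haar measure. In these coordinates, $e^{-\gamma}\Omega e^\gamma\Omega$ lies in the box
\[
|t_i|\le b_i=c\max\big(1,e^{-\alpha_i(\gamma)}\big),\qquad|H|\le c,
\]
for some $c$ independent of $\gamma$. Using left invariance, and then integrating in $H,t_d,\dots,t_1$ in turn, we get
\[
\int_{\Omega e^\gamma\Omega}f(xy)\,dy\lesssim b_1\cdots b_d\,\big(\cM_1\cdots\cM_d\,\mathcal A_cf\big)(xe^\gamma).
\]
The product $b_1\cdots b_d$ equals $c^de^{\rho(\gamma^+-\gamma)}$, because
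\[
\tfrac12\sum_{\alpha\in\Sigma^+}m_\alpha\big(|\alpha(\gamma)|-\alpha(\gamma)\big)=\rho(\gamma^+)-\rho(\gamma).
\]
We take $\cN$ to be the sum of the operators $\cM_1\cdots\cM_d\,\mathcal A_c$ over all orderings of the basis.
\end{proof}

\begin{prop}\label{prop:tube}
For every compact $\Omega\subset S$ and $0\le m\le\ell$, there is an admissible operator $\cN$ such that, for all $f\ge0$, $x\in S$, and $\gamma_0,\dots,\gamma_m\in\fa$,
\[
\int_{\Omega e^{\gamma_0}\Omega\cdots\Omega e^{\gamma_m}\Omega}f(xy)\,dy\lesssim\exp\Big(\sum_{j=0}^m\rho(\gamma_j^+-\gamma_j)\Big)\,\cN f\big(xe^{\gamma_0+\dots+\gamma_m}\big).
\]
\end{prop}

\begin{proof}
Let $U$ be a compact symmetric neighborhood of $1$ in $S$. For compact sets $E,F\subset S$ and $\phi\ge0$, we have
\begin{equation}\label{eq:product}
\int_{EU}\int_{UF}\phi(yz)\,dz\,dy=\int_S\phi(q)\,\big|\{y\in EU:y^{-1}q\in UF\}\big|\,dq\ge|U|\int_{EF}\phi.
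\end{equation}
Indeed, if $q=q_1q_2$ with $q_1\in E$ and $q_2\in F$, then the set in the middle contains $q_1U$.

We now induct on $m$, the case $m=0$ being Lemma~\ref{lem:step}. Apply \eqref{eq:product} with $E=\Omega e^{\gamma_0}$ and $F=\Omega e^{\gamma_1}\cdots e^{\gamma_m}\Omega$. Put $\gamma'=\gamma_1+\dots+\gamma_m$. By induction, there is an admissible $\cN'$ such that
\[
\int_{UF}f(xyz)\,dz\lesssim\exp\Big(\sum_{j=1}^m\rho(\gamma_j^+-\gamma_j)\Big)\,(R_{\gamma'}\cN'f)(xy).
\]
Integrate over $y\in\Omega e^{\gamma_0}U$ using Lemma~\ref{lem:step}. The operator supplied by that lemma commutes with $R_{\gamma'}$, and its composition with $\cN'$ is the required $\cN$.
\end{proof}

\subsection{Summing over paths}\label{sec:sum}

\begin{proof}[Proof of Theorem~\ref{thm:pointwise}]
Suppose first that $\lambda\in\R_{>0}\cV$. We prove \eqref{eq:pointwise} with $xD'_\lambda$ in place of $D_\lambda(x)$. Let $\Omega$ be as in Proposition~\ref{prop:shadow}, and let $\pi$ be a folded path of shape $\lambda$. Its steps satisfy $\sum_j\gamma_j^+=\lambda$ and $\sum_j\gamma_j=w_0\lambda+\eta(\pi)$, so
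\[
\sum_j\rho(\gamma_j^+-\gamma_j)=2\rho(\lambda)-\rho(\eta(\pi)).
\]
We may add any element of $\cQ_1$ to the last step, at the cost of a fixed enlargement of $\Omega$. Proposition~\ref{prop:tube} therefore gives
\[
\int_{T_\Omega(\pi)}f(xy)\,dy\lesssim e^{2\rho(\lambda)-\rho(\eta)}\,\cN f\big(xe^{w_0\lambda+\eta}\big)\qquad\text{for all }\eta\in\eta(\pi)+\cQ_1.
\]
Average over these $\eta$ and sum over $\pi$. Proposition~\ref{prop:shadow} and Lemma~\ref{lem:count} now yield the desired inequality.

Next let $\lambda\in\fa^+$ be arbitrary. Put $\Lambda=C_0\br\lambda\rho$, and note that $w_0\Lambda=-\Lambda$ and $\kappa(e^{-\Lambda})=\Lambda$. Let $\Theta=\{\theta\in\cQ:|\theta|\le2|\lambda|+3\}$. Choose the constant $C_0$ so large that $\lambda_\theta=\lambda+\Lambda-\theta$ lies in $\R_{>0}\cV$ for all $\theta\in\Theta$.

If $y\in D_\lambda$, then \eqref{eq:triangle} shows that $\kappa(ye^{-\Lambda})=\kappa(y)+\Lambda-\theta_0$ for some $\theta_0\in\cQ$ with $|\theta_0|\le2|\lambda|+2$. Hence $ye^{-\Lambda}\in D'_{\lambda_\theta}$ for every $\theta\in\theta_0+\cQ_1\subset\Theta$. By \eqref{eq:modular}, followed by the first case applied to $R_\Lambda f$,
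\begin{align*}
\int_{D_\lambda}f(xy)\,dy&\lesssim e^{-2\rho(\Lambda)}\int_\Theta\int_{D'_{\lambda_\theta}}R_\Lambda f(xz)\,dz\,d\theta\\
&\lesssim e^{2\rho(\lambda)}\int_\Theta\int_{\substack{\eta\in\cQ\\ |\eta|\lesssim\br\lambda}}\br\eta^{\ell-r}e^{-2\rho(\theta)-\rho(\eta)}\,\cN f\big(xe^{w_0\lambda+\eta-w_0\theta}\big)\,d\eta\,d\theta.
\end{align*}
Substitute $\eta'=\eta-w_0\theta$. Then $\eta'\in\cQ$ and $\rho(\eta')=\rho(\eta)+\rho(\theta)$, so that $\br\eta\lesssim\br{\eta'}\lesssim\br\lambda$. The exponential factor becomes $e^{-\rho(\theta)}e^{-\rho(\eta')}$. Since $\int_\cQ e^{-\rho(\theta)}d\theta$ is finite, \eqref{eq:pointwise} follows.
\end{proof}

\section{The upper bounds}\label{sec:upper}

In Section~\ref{sec:I} we isolate the operator responsible for the critical exponent $2$, and use it to bound $\cS$. The uncentered operator is treated in Section~\ref{sec:uncentered}.

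\subsection{Integration in the direction of $\rho$}\label{sec:I}

For $g\ge0$, define
\[
\cI g(x)=\int_\R e^{-u}g(xe^{u\rho})\,du.
\]

\begin{lemma}\label{lem:I}
For all $a>0$, we have $|\{\cI g>a\}|\le a^{-2}\|g\|_{2,1}^2$.
\end{lemma}

\begin{proof}
For $z\in S_0$, put $\Gamma g(z)=\int_\R e^ug(ze^{-u\rho})\,du$. Then $\cI g(ze^{-u\rho})=e^{-u}\Gamma g(z)$, so \eqref{eq:coords} gives
\[
|\{\cI g>a\}|=\tfrac12a^{-2}\|\Gamma g\|_{L^2(S_0)}^2.
\]
Every set $J\subset(0,\infty)$ satisfies $(\int_Jds)^2\le2\int_Js\,ds$. With $s=e^u$, this shows that $\|\Gamma1_E\|_{L^2(S_0)}^2\le2|E|$ for every $E\subset S$. Writing $g=\int_0^\infty1_{\{g>b\}}\,db$ and applying Minkowski's inequality, we obtain $\|\Gamma g\|_{L^2(S_0)}\le\sqrt2\,\|g\|_{2,1}$.
\end{proof}

\begin{prop}\label{prop:centered}
The operator $\cS$ is bounded from $L^{2,1}(X)$ to $L^{2,\infty}(X)$.
\end{prop}

\begin{proof}
Let $f\ge0$. Substituting $\gamma=w_0\lambda+\eta$ in \eqref{eq:pointwise} gives
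\[
\int_{D_\lambda(x)}f\lesssim\br\lambda^{\ell-r}e^{\rho(\lambda)}\int_{|\gamma|\lesssim\br\lambda}e^{-\rho(\gamma)}\cN f(xe^\gamma)\,d\gamma\lesssim\br\lambda^{\ell-1}e^{\rho(\lambda)}\,\cI\cM_\perp\cN f(x),
\]
where we integrated first over the component of $\gamma$ in $\rho^\perp$. Thus $\cS f\lesssim\cI\cM_\perp\cN f$. Since $\cM_\perp\cN$ is bounded on $L^{2,1}$, Lemma~\ref{lem:I} applies.
\end{proof}

\subsection{The uncentered operator}\label{sec:uncentered}

Proposition~\ref{prop:centered} controls uncentered averages only up to a power of the radius. To avoid this loss, we view each ball from the points lying far below its center. Let $N_1=\{n\in N:d(o,no)<1\}$. For $R\ge3$, put
\[
\mathcal C_R=\{a\rho+\xi: R-3<a<R-2,\ \xi\in\rho^\perp,\ |\xi|<\sqrt R\}.
\]
The \emph{bulk} of the ball $B=B(y,R)$ is the open set
\[
B^\circ=\{yne^{-\mu}:n\in N_1,\ \mu\in\mathcal C_R\}.
\]
Every $\mu\in\mathcal C_R$ has $|\mu|\le R-1$, so $B^\circ\subset B$. By \eqref{eq:volume},
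\begin{equation}\label{eq:bulk}
|B^\circ|\asymp\int_{\mathcal C_R}e^{2\rho(\mu)}d\mu\asymp|B|.
\end{equation}

\begin{lemma}\label{lem:bulk}
Let $f\ge0$ and $g=\cM_\perp\cM_\perp\cN f$, with $\cN$ as in Theorem~\ref{thm:pointwise}. If $B$ is a ball of radius $R\ge3$ and $x\in B^\circ$, then
\[
\frac1{|B|}\int_Bf\lesssim\int_{-5}^\infty(6+u)^{\ell-1}e^{-u}g(xe^{u\rho})\,du.
\]
\end{lemma}

\begin{proof}
If $\eta\in\cQ$ and $\rho(\eta)=s$, then the component of $\eta$ in $\rho^\perp$ has norm $O(s)$. Integrating over this component in \eqref{eq:pointwise}, we find that for all $x'\in S$,
\begin{equation}\label{eq:shell2}
\int_{D_\lambda(x')}f\lesssim e^{2\rho(\lambda)}\int_0^\infty(1+s)^{\ell-1}e^{-s}\,\cM_\perp\cN f\big(x'e^{w_0\lambda+s\rho}\big)\,ds.
\end{equation}

Write $B=B(y,R)$ and $x=yne^{-\mu}$, with $n\in N_1$ and $\mu=a\rho+\xi_0\in\mathcal C_R$. The point $x'=xe^\mu=yn$ is within distance $1$ of $y$, so $B\subset B(x',R+1)$. Therefore
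\begin{equation}\label{eq:ballshell}
\int_Bf\lesssim\int_{\lambda\in\fa^+,\ |\lambda|\le R+2}\Big(\int_{D_\lambda(x')}f\Big)\,d\lambda.
\end{equation}
For $\lambda$ in this range, write $-w_0\lambda=(R+2-b)\rho+\xi$ with $\xi\in\rho^\perp$. Then $b\ge0$ and $|\xi|^2\le2b(R+2)$. With $c=R+2-a\in(4,5)$, we have
\[
\mu+w_0\lambda=(b-c)\rho+(\xi_0-\xi),\qquad|\xi_0-\xi|\lesssim\sqrt{R(1+b)}.
\]
Insert \eqref{eq:shell2} into \eqref{eq:ballshell}, and bound the integral over $\xi$ by a second application of $\cM_\perp$. This produces a factor $(R(1+b))^{(r-1)/2}$. Dividing by \eqref{eq:volume} gives
\[
\frac1{|B|}\int_Bf\lesssim\int_0^\infty\!\!\int_0^\infty(1+b)^{(r-1)/2}e^{-2b}(1+s)^{\ell-1}e^{-s}\,g\big(xe^{(b+s-c)\rho}\big)\,ds\,db.
\]
Now substitute $u=b+s-c$. Then $1+s\le6+u$ and $e^{-2b-s}\le e^{-b}e^{-u}$, and the remaining integral over $b$ converges.
\end{proof}

\begin{prop}\label{prop:upper}
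For all $E\subset X$ and $0<\delta<1$,
\[
|\{\cM1_E>\delta\}|\lesssim\delta^{-2}\log^{2\ell-2}(e/\delta)\,|E|.
\]
\end{prop}

\begin{proof}
The set in question is the union of the balls $B$ with $|B\cap E|>\delta|B|$. Balls of bounded radius are doubling. By the Vitali covering lemma, those of radius less than $3$ cover a set of measure $O(\delta^{-1}|E|)$.

Let $U$ be the union of the remaining balls, and let $U^\circ$ be the union of their bulks. By \eqref{eq:bulk}, the function $\cM1_{U^\circ}$ is bounded below on $U$ by a positive constant depending only on $X$. Theorem~\ref{thm:ionescu} with $p=3$ then gives $|U|\lesssim|U^\circ|$.

Apply Lemma~\ref{lem:bulk} to $f=1_E$. By admissibility, $g\lesssim1$ everywhere and $\|g\|_{2,1}\lesssim|E|^{1/2}$. Let $L=C_1\log(e/\delta)$. If the constant $C_1$ is large enough, then the range $u>L$ contributes at most $\delta/2$ to the bound in that lemma. Hence every $x\in U^\circ$ satisfies
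\[
\delta\lesssim\int_{-5}^L(6+u)^{\ell-1}e^{-u}g(xe^{u\rho})\,du\lesssim L^{\ell-1}\,\cI g(x).
\]
Lemma~\ref{lem:I} now shows that $|U^\circ|\lesssim\delta^{-2}L^{2\ell-2}|E|$.
\end{proof}

\section{Sharpness and consequences}\label{sec:sharp}

The extremal sets are large pieces of a layer of constant depth. We construct them in Section~\ref{sec:layers} and use them to finish the proofs of Theorems~\ref{thm:main} and~\ref{thm:centered}. Corollary~\ref{cor:main} is proved in Section~\ref{sec:consequences}.

\subsection{Horospherical layers}\label{sec:layers}

For large $R$, every positive root is comparable to $R$ on $\mathcal C_R$, and the set $K\exp(\mathcal C_R)o\subset B(o,R)$ has measure comparable to $V(R)$. Since $B(o,R)$ is $K$-invariant, \eqref{eq:anker} gives
\begin{equation}\label{eq:mass}
\int_{B(o,R)}e^{-h}=\int_{B(o,R)}\varphi_0\gtrsim R^\ell e^{-R}V(R).
\end{equation}

\begin{lemma}\label{lem:layer}
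For every sufficiently large $R$, there are an integer $j$ with $|j|\le R+1$, a compact set $F\subset S_0$ of Haar measure $|F|_0>0$, and a compact set $E\subset X$, such that $|E|\lesssim e^{2j}|F|_0$ and
\[
|E\cap B(z,R)|\gtrsim R^{\ell-1}e^{j-R}V(R)\qquad\text{for all }z\in F.
\]
\end{lemma}

\begin{proof}
On $B(o,R)$ we have $|h|\le R$. By \eqref{eq:mass} and the pigeonhole principle, there is an integer $j$ with $|j|\le R+1$ such that the set $Z=B(o,R)\cap\{j\le h\le j+1\}$ satisfies $|Z|\gtrsim R^{\ell-1}e^{j-R}V(R)$.

Let $A_j=\{e^{-u\rho}:j\le u\le j+1\}$, and choose a compact set $Y\subset S_0$ with $Z\subset YA_j$. The F{\o}lner property of $S_0$ provides $F$ with $|FY|_0\le2|F|_0$. Put $E=FYA_j$. The bound on $|E|$ follows from \eqref{eq:coords}, and $E\cap B(z,R)$ contains $zZ$ for every $z\in F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is Proposition~\ref{prop:upper}. The supremum is always at least $1$, so for the lower bound we may assume that $\delta$ is small. Apply Lemma~\ref{lem:layer} with $R=\frac13\log(1/\delta)$.

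For $z\in F$ and $0\le b\le2R$, the ball $B_z=B(ze^{-b\rho},R+b)$ contains $B(z,R)$. By \eqref{eq:volume}, the density of $E$ in $B_z$ is at least $cR^{\ell-1}e^{j-R-2b}$, where $c>0$ depends only on $X$. Define $b$ by
\[
cR^{\ell-1}e^{j-R-2b}=2\delta.
\]
Then $2b=2R+j+O(\log R)$, so $0\le b\le2R$ once $\delta$ is small. Thus $\cM1_E>\delta$ on each $B_z$. This ball contains $ze^{-u\rho}$ whenever $R+2b-1<u<R+2b$. By \eqref{eq:coords},
\[
\frac{|\{\cM1_E>\delta\}|}{|E|}\gtrsim e^{2(R+2b-j)}\asymp\delta^{-2}R^{2\ell-2}\asymp\delta^{-2}\log^{2\ell-2}(e/\delta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:centered}]
Boundedness is Proposition~\ref{prop:centered}. Suppose that it also held with the exponent $1-\ell+\varepsilon$, for some $\varepsilon>0$. Let $T_Rf(x)=\int_{B(x,R+1)}f$. Integrating over shells as in \eqref{eq:ballshell}, we would find that $T_R$ maps $L^{2,1}$ to $L^{2,\infty}$ with norm at most a constant times
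\[
\int_{|\lambda|\le R+2}\br\lambda^{\ell-1-\varepsilon}e^{\rho(\lambda)}d\lambda\asymp R^{\ell-1-\varepsilon}e^{-R}V(R).
\]
On the other hand, take $E$ from Lemma~\ref{lem:layer}. Then $T_R1_E\gtrsim R^{\ell-1}e^{j-R}V(R)$ on the set $\{ze^{-u\rho}:z\in F,\ 0\le u\le1\}$, which has measure $\gtrsim e^{-2j}|E|$. So the norm of $T_R$ is $\gtrsim R^{\ell-1}e^{-R}V(R)$, a contradiction for large $R$.
\end{proof}

\subsection{Rearrangements, operator norms, and coverings}\label{sec:consequences}

Let $E,U\subset X$ have finite measure, and let $0<\delta_0<1$. Integrating the bound of Proposition~\ref{prop:upper} over $\delta_0<\delta<1$ gives
\begin{equation}\label{eq:integrated}
\int_U\cM1_E\le\delta_0|U|+C\delta_0^{-1}\log^{2\ell-2}(e/\delta_0)\,|E|.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (1), put $\psi(s)=s^{-1/2}\log^{\ell-1}(e/s)$, which is decreasing on $(0,1]$. Let $|U|=t$ and $q=|E|/t>0$. We claim that
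\[
\frac1t\int_U\cM1_E\lesssim\int_0^{\min(q,1)}\psi(s)\,ds.
\]
If $q\ge1$, or if $q<1$ and $q\psi(q)\ge1$, this follows from $\cM1_E\le1$. Otherwise it follows from \eqref{eq:integrated} with $\delta_0=q\psi(q)\ge q$. Now use $\cM f\le\int_0^\infty\cM1_{\{|f|>a\}}\,da$ and Fubini's theorem to obtain
\[
\frac1t\int_U\cM f\lesssim\int_0^1f^*(ts)\psi(s)\,ds.
\]
The supremum of the left side over all $U$ of measure $t$ is at least $(\cM f)^*(t)$.

For (2), part (1) and Minkowski's inequality give
\[
\|\cM\|_{L^p\to L^p}\lesssim\int_0^1s^{-1/p}\psi(s)\,ds\lesssim(p-2)^{-\ell}.
\]
For the lower bound we may assume that $p$ is close to $2$. Let $R=(1-2/p)^{-1}$, and consider the character $\chi=e^{-2h/p}$ of $S$. It is comparable to $e^{-h}$ on $B(o,R)$. The ball $Y=e^{(R-1)\rho}B(o,R)$ contains $o$, and by \eqref{eq:mass} the average of $\chi$ over $Y$ is $\gtrsim R^\ell$. The measure $\chi^p\,dx$ is a right Haar measure on $S$. Choose $F\subset S$ by the F{\o}lner property for the closure of $Y$, and put $f=\chi1_{FY}$. Averaging over the ball $xY$ shows that $\cM f(x)\gtrsim R^\ell\chi(x)$ for $x\in F$. Hence $\|\cM f\|_p\gtrsim R^\ell\|f\|_p$, and $R\asymp(p-2)^{-1}$.

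For (3), we use the selection procedure of C\'ordoba and Fefferman \cite{CF}. Go through the balls in any order, and keep a ball if at least half of it lies outside the balls already kept. Let $U'$ be the union of the kept balls $B_j$. Then $\cM1_{U'}>1/2$ on $U$, so $|U|\lesssim|U'|$.

Let $E=\{\sum_j1_{B_j}>m\}$. The parts of the $B_j$ not covered by earlier kept balls are disjoint, and each has measure at least $|B_j|/2$. Therefore
\[
m|E|\le\sum_j|B_j\cap E|\le2\int_U\cM1_E.
\]
Put $\delta_0=C_2m^{-1}\log^{2\ell-2}(em)$, with $C_2$ a large constant. If $\delta_0\ge1$, then $m|E|\le2|U|\le2\delta_0|U|$. Otherwise \eqref{eq:integrated} gives $m|E|\le2\delta_0|U|+\frac12m|E|$. In both cases $|E|\le4\delta_0m^{-1}|U|$, as required.
\end{proof}

\end{document}
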